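# The sharp second-order Sobolev inequality for the gradient: extremals, stability and weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the best constant in $\|\Delta u\|_2^2\ge C\|\nabla u\|_{2n/(n-2)}^2$ on $\mathbb R^n$ for every $n\ge4$, classify the extremals, and prove quadratic stability. The extremals are radial up to translations if $n\ge5$, and up to Möbius transformations if $n=4$. For $n=3$ radial functions are not optimal. We also find the best constants in a two-parameter family of second-order Caffarelli–Kohn–Nirenberg inequalities. The proof applies a sharp Sobolev inequality on each level set of $u$.

## 1. Introduction

Let $n\ge 3$ and $2^*=2n/(n-2)$. Let $\mathcal D$ be the space of real functions on $\mathbb R^n$, modulo constants, with $\nabla u\in L^{2^*}$ and $\nabla^2u\in L^2$. It is a Hilbert space with norm $\|u\|=\|\Delta u\|_2=\|\nabla^2u\|_2$, and $C_c^\infty$ is dense in it.

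We study the second-order Caffarelli–Kohn–Nirenberg (CKN) inequalities, which go back to Lin [Lin]:

$$\int_{\mathbb R^n}\frac{|\Delta u|^2}{|x|^{2a}}\,dx\ \ge\ C\Big(\int_{\mathbb R^n}\frac{|\nabla u|^p}{|x|^{bp}}\,dx\Big)^{2/p},\qquad 2\le p\le2^*,\quad b=a+\frac np-\frac{n-2}2. \tag{1.1}$$

The basic case $a=b=0$, $p=2^*$ is the Sobolev embedding $\dot H^2\subset\dot W^{1,2^*}$. Equivalently, it is the Sobolev inequality for curl-free vector fields.

### Previous results

Duong and Nguyen [DN1] point out how little is known about sharp higher-order CKN inequalities. The closest results are the following.

* **Quadratic inequalities.** For $p=2$, (1.1) is the Hardy–Rellich inequality, whose best constants are known [TZ, CaMu]. Sharp second-order uncertainty principles, their weighted versions and their stability are proved in [CFL, DN1, DN2]. All the integrals in these problems decouple in spherical harmonics.
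* **Radial functions.** For radial $u$, (1.1) reduces to a classical one-dimensional inequality; see [Mu]. The sharp non-quadratic inequalities of [DN1, Theorem 1.3] are also restricted to radial functions.
* **Other right-hand sides.** Lieb [Lieb] found the best constant for $\dot H^2\subset L^{2n/(n-4)}$. Frank, Ge, Wang and Wei [FGWW] recently proved a sharp inequality between total $Q$-curvature and total scalar curvature. Neither result gives the best constant in (1.1).

To my knowledge, the best constant in (1.1) among all functions was not known for any $p>2$. In the basic case, the scalar Sobolev inequality [Au1, Ta] gives the lower bound $S_n=\frac{n(n-2)}4|\mathbb S^n|^{2/n}$, and radial functions give an upper bound.

The difficulty is the lack of a suitable rearrangement. For example, the symmetrization of gradient fields by Ignat, Nahon and Nguyen [INN] lowers $\|\Delta u\|_2$ for $n\ge5$, but it also lowers $\|\nabla u\|_p$ for $p>2$.

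### New results

Define the constant $C_n$ and the radial function $u_*$ by

$$C_n=\Big(\frac n{n-2}\Big)^{2-\frac2n}S_n,\qquad \nabla u_*(x)=\frac{x}{\big(1+|x|^{\frac{2n}{n-2}}\big)^{\frac{n-2}2}} .$$

For $n=4$ we have $C_4=16\pi/\sqrt3$ and $u_*=\frac12\arctan|x|^2$.

**Theorem 1.** *Let $n\ge4$. Every $u\in\mathcal D$ satisfies*

$$\int_{\mathbb R^n}|\Delta u|^2\,dx\ \ge\ C_n\Big(\int_{\mathbb R^n}|\nabla u|^{\frac{2n}{n-2}}dx\Big)^{\frac{n-2}n}. \tag{1.2}$$

*The set $\mathcal M\subset\mathcal D$ on which equality holds consists exactly of*

* *the functions $\kappa\,u_*(\lambda(x-x_0))$ with $\kappa\in\mathbb R$, $\lambda>0$, $x_0\in\mathbb R^n$, if $n\ge5$;*
* *the functions $\kappa\,u_*\circ\Psi$ with $\kappa\in\mathbb R$ and $\Psi$ a Möbius transformation, if $n=4$.*

*For $n=3$, $C_3=3^{4/3}S_3$ is the best constant for radial functions, but the best constant on $\mathcal D$ is at most $3S_3$.*

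**Theorem 2.** *For each $n\ge4$ there is $c_n>0$ such that all $u\in\mathcal D$ satisfy*

$$\delta(u):=\|\Delta u\|_2^2-C_n\|\nabla u\|_{2^*}^2\ \ge\ c_n\inf_{v\in\mathcal M}\|\Delta(u-v)\|_2^2 .$$

**Theorem 3.** *Let $n\ge4$, $-n/4\le a\le0$ and $2<p\le2^*$. If $n\le6$, assume also that $p=2^*$ or $a\le-\frac12$. Put $\ell=\frac n2+a$. Then the best constant in (1.1) on $C_c^\infty(\mathbb R^n)$ is*

$$C(n,a,p)=\frac{p\,\ell^2}2\left[\frac{2\,|\mathbb S^{n-1}|}{(p-2)\,\ell}\,\mathrm B\Big(\frac12,\frac p{p-2}\Big)\right]^{1-\frac2p},$$

*where $\mathrm B$ is the Beta function. Equality holds for the radial function with $\nabla u=|x|^{2a}x\,(1+|x|^{(p-2)\ell})^{-2/(p-2)}$.*

One has $C(n,0,2^*)=C_n$. The restriction $a\le0$ cannot be dropped when $p=2^*$. Indeed, translating test functions to infinity shows that the best constant is at most $C_n$, while $C(n,a,2^*)>C_n$ for $a>0$.

We do not determine the best constant for $n=3$ or outside the range of Theorem 3, and we do not classify the weighted extremals. The constant $c_n$ comes from a compactness argument.

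### Method

We split $\int|\Delta u|^2$ exactly into three parts:

1. a square, which controls the variation in $t$ of the flux $\int_{\{u=t\}}|\nabla u|^{2(n-1)/(n-2)}$;
2. a conformally invariant energy of $|\nabla u|^{1/2}$ on the level sets;
3. a remainder, whose coefficients are nonnegative when $n\ge4$.

The second part is bounded below by the sharp $L^2$ Michael–Simon inequality. What is left is a one-dimensional problem for the flux, which can be solved exactly.

Throughout, $d=n-1$ and $\sigma=|\mathbb S^d|$. We assume $n\ge4$ except in §4.2.

## 2. The Sobolev inequality on a hypersurface

Let $\Sigma\subset\mathbb R^{d+1}$ be a nonempty smooth hypersurface without boundary, not necessarily closed or connected. Let $\nu$ be a unit normal field, $A=\nabla\nu$ and $H=\operatorname{tr}A$. Write $\mathring A$ for the trace-free part of $A$. Put $s=2d/(d-2)$ and

$$\mathcal Q_\Sigma(\phi)=\int_\Sigma\Big(\frac4{d(d-2)}|\nabla\phi|^2+\frac{H^2}{d^2}\phi^2\Big).$$

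Call $\phi$ *admissible* if it is smooth and positive, and $\{\phi\ge\varepsilon\}$ is compact for every $\varepsilon>0$.

**Proposition 4.** *Every admissible $\phi$ satisfies $\mathcal Q_\Sigma(\phi)\ge\sigma^{2/d}\|\phi\|_{L^s(\Sigma)}^2$. If $\Sigma$ is bounded and the two sides are finite and equal, then $\Sigma$ is a round sphere and $\phi^{-2/(d-2)}$ is the restriction of an affine function.*

The inequality is the hypersurface case of the sharp $L^2$ Michael–Simon inequality of Case and Mengesha [CM], who adapt an argument of Frank and Lieb. We need the equality statement on possibly incomplete hypersurfaces, so we give a different, short proof. It uses Brendle's form of the Alexandrov–Bakelman–Pucci method [Br]. Related transport arguments for minimal submanifolds appear in [BKM, XZ].

**Proof. Step 1: a volume bound for solutions.** Suppose that $\Sigma$ is bounded and connected, and that an admissible $\phi$ solves

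$$-\frac4{d(d-2)}\Delta\phi+\frac{H^2}{d^2}\phi=\phi^{s-1}. \tag{2.1}$$

We show that $\int_\Sigma\phi^s\ge\sigma$. Put $\rho=\phi^{-2/(d-2)}$, $z=\rho H/d$ and $L=(1+|\nabla\rho|^2)^{1/2}$. Then (2.1) becomes

$$\tfrac2d\,\rho\,\Delta\rho=L^2-z^2 .$$

For each $\xi\in\mathbb R^{d+1}$, the function $\rho(x)-\xi\cdot x$ attains its minimum on $\Sigma$. At a minimum point, $\xi=\nabla\rho+y\nu$ for some $y\in\mathbb R$, and $\nabla^2\rho+yA\ge0$. Hence $(x,y)\mapsto\nabla\rho+y\nu$ maps the set $\{\nabla^2\rho+yA\ge0\}\subset\Sigma\times\mathbb R$ onto $\mathbb R^{d+1}$. On this set its Jacobian is

$$\det(\nabla^2\rho+yA)\le\Big(\frac{\Delta\rho+yH}d\Big)^d=\Big(\frac{L^2+y^2-(y-z)^2}{2\rho}\Big)^d .$$

The area formula gives

$$\int_{\mathbb R^{d+1}}\frac{d\xi}{(1+|\xi|^2)^{d+\frac12}}\le\int_\Sigma\frac1{(2\rho)^d}\int_{\mathbb R}\Big(1-\frac{(y-z)^2}{L^2+y^2}\Big)_+^d\frac{dy}{\sqrt{L^2+y^2}}. \tag{2.2}$$

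The inner integral does not depend on $z$ or $L$. To see this, put $y=L\sinh\tau$, so that the measure becomes $d\tau$. For $\gamma>0$, the condition $|y-z|<\tanh\gamma\,\sqrt{L^2+y^2}$ reads

$$\sinh(\tau-\gamma)<\frac zL\cosh\gamma<\sinh(\tau+\gamma).$$

This defines an interval of length $2\gamma$, whatever $z$ and $L$ are. So the inner integral equals its value for $z=0$, namely $I=\int_{\mathbb R}(1+y^2)^{-d-1/2}dy$.

The left side of (2.2) equals $I\int_{\mathbb R^d}(1+|\xi'|^2)^{-d}d\xi'=2^{-d}\sigma I$. Therefore $\int\phi^s=\int\rho^{-d}\ge\sigma$.

Suppose that $\int\phi^s=\sigma$. Then $\nabla^2\rho+yA$ is a multiple of the identity wherever its trace is positive. For each $x$, this includes all $y$ near $z(x)$. Thus both $A$ and $\nabla^2\rho$ are pure trace.

It follows that $\Sigma$ is an open subset of a sphere or a hyperplane, and that $\rho$ is the restriction of a polynomial $c_0+\xi_0\cdot x+c_1|x|^2$. In particular $\rho$ is bounded. By admissibility $\Sigma$ is compact, so it is a whole sphere, and $\rho$ is affine on it.

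**Step 2: the inequality.** Let $\Omega\Subset\Sigma$ be a connected smooth domain, possibly a closed component of $\Sigma$. Let $Y$ be the infimum of $\mathcal Q_\Sigma(\phi)/\|\phi\|_s^2$ on $H^1_0(\Omega)$. The form is coercive, because either $\partial\Omega\ne\emptyset$ or $H\not\equiv0$ on $\Omega$. So $Y>0$.

Suppose that $Y<\sigma^{2/d}=\frac4{d(d-2)}S_d$. By the standard existence theorem below the Euclidean Sobolev threshold [Au2, BN], there is a minimizer which is smooth and positive in $\Omega$ and vanishes continuously on $\partial\Omega$. A multiple of it solves (2.1) and has $\int\phi^s=Y^{d/2}<\sigma$. This contradicts Step 1 applied to $\Omega$.

By subadditivity of $t\mapsto t^{2/s}$, the inequality therefore holds for all compactly supported Lipschitz functions on $\Sigma$. For admissible $\phi$, apply it to $(\phi-\varepsilon)_+$ and let $\varepsilon\downarrow0$.

**Step 3: equality.** Strict subadditivity forces $\Sigma$ to be connected. Small compactly supported variations of $\phi$ are admissible, so a multiple of $\phi$ solves (2.1) with $\int\phi^s=\sigma$. Now apply Step 1. ∎

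## 3. Level sets and a flux inequality

In this section $-n/2<a\le0$ and $2<p\le2^*$. Put

$$\ell=\frac n2+a,\qquad q=\frac{p+2}2,\qquad\theta=d\,\frac{p-2}{p+2}\in(0,1].$$

Then $\frac1q=\frac{d-\theta}{2d}$. For Theorem 1 only the case $a=0$, $p=2^*$ is needed, and there $\theta=1$.

### 3.1 Radial functions

Write $r=|x|$ and $\omega=x/r$. If $u$ is radial and $u'(r)=r^{a-\frac{n-2}2}F(\log r)$ with $F\in H^1(\mathbb R)$, then $\Delta u=r^{a-\frac n2}(F'+\ell F)$. Hence

$$\int r^{-2a}|\Delta u|^2=\sigma\int_{\mathbb R}(F'^2+\ell^2F^2),\qquad\int r^{-bp}|\nabla u|^p=\sigma\int_{\mathbb R}|F|^p. \tag{3.1}$$

The function $F_*(\tau)=\cosh\big(\frac{p-2}2\ell\tau\big)^{-2/(p-2)}$ satisfies

$$F_*'^2=\ell^2(F_*^2-F_*^p),\qquad -F_*''+\ell^2F_*=\tfrac p2\ell^2F_*^{p-1}.$$

Let $N=\int F_*^p=\frac2{(p-2)\ell}\mathrm B(\frac12,\frac p{p-2})$. The two equations give

$$\int(F_*'^2+\ell^2F_*^2)=\frac p2\ell^2N,\qquad 4\ell\int_0^1\sqrt{y^2-y^p}\,dy=2\int F_*'^2=\frac{p-2}2\ell^2N. \tag{3.2}$$

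So $F_*$ gives equality in (1.1) with the constant $\frac p2\ell^2(\sigma N)^{1-2/p}=C(n,a,p)$. Up to a constant factor, it corresponds to the radial functions in Theorems 1 and 3. Each $F\in C_c^\infty(\mathbb R)$ comes from some $u\in C_c^\infty(\mathbb R^n)$. Therefore the constants in these theorems cannot be increased.

### 3.2 The Hessian along level sets

Let $g=|\nabla u|$. On $\Gamma=\{g>0\}$ put $\nu=\nabla u/g$ and $c=\omega\cdot\nu$. Let $A$, $H$ and the tangential gradient $\nabla_T$ refer to the level hypersurfaces $\Sigma_t=\{u=t\}\cap\Gamma$, and write $g_\nu=\nu\cdot\nabla g$.

The normal, mixed and tangential blocks of $\nabla^2u$ are $g_\nu$, $\nabla_Tg$ and $gA$. Thus, as in [SZ],

$$\Delta u=g_\nu+gH,\qquad|\nabla^2u|^2=g_\nu^2+2|\nabla_Tg|^2+g^2|A|^2,\qquad\partial_\nu\nu=\frac{\nabla_Tg}g .$$

Expanding both sides shows that, for every $\lambda\in\mathbb R$,

$$(\Delta u)^2=(g_\nu+\lambda gH)^2+(1-\lambda)\Big[2|\nabla_Tg|^2+g^2|\mathring A|^2+\big(\tfrac1d+\lambda\big)g^2H^2+(\Delta u)^2-|\nabla^2u|^2\Big]. \tag{3.3}$$

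Since $\nabla^2u=0$ a.e. outside $\Gamma$, the volume integrals below may all be taken over $\Gamma$.

### 3.3 The flux inequality

Assume one of the following.

* **(A)** $u\in C_c^\infty(\mathbb R^n)$.
* **(B)** $a=0$, $p=2^*$, and $u\in\mathcal D\cap C^2$ is smooth on $\Gamma$ and tends to $0$ at infinity.

For $t\notin\{0,u(0)\}$, the set $\Sigma_t$ is a bounded smooth hypersurface, possibly empty, and $\phi=r^{-a}\sqrt g$ is admissible on it. Define

$$P_1(t)=\sigma^{2/d}\|\phi\|_{L^s(\Sigma_t)}^2,\qquad P_0(t)=\int_{\Sigma_t}\frac{\phi^2}{r^2},$$

$$Z_\theta=g_\nu+\frac{d-\theta}{2d}\,gH-\Big(a+\frac{1-\theta}2\Big)\frac{gc}r .$$

**Proposition 5.** *Let $M=\int r^{-bp}g^p\,dx$. Then*

$$\int r^{-2a}Z_\theta^2\,dx+\ell^2\int_{\mathbb R}\big(\theta P_1+(1-\theta)P_0\big)\,dt\ \ge\ C(n,a,p)\,M^{2/p}. \tag{3.4}$$

*If equality holds in case (B), then $\nabla_T(Z_1g^{-p/2})=0$ on $\Gamma$.*

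**Proof.** We may assume that $u$ is not constant. Put

$$w=r^{\frac{n-2}2-a}g,\qquad X=w^qr^{-d}\nu,\qquad J(t)=\int_{\Sigma_t}w^qr^{-d},$$

$$\mu(t)=\int_{\Sigma_t}\frac{w^pr^{-n}}g,\qquad\zeta(t)=\int_{\Sigma_t}\frac{r^{-2a}Z_\theta^2}g .$$

By the coarea formula, $\int\mu\,dt=M$ and $\int\zeta\,dt=\int r^{-2a}Z_\theta^2\,dx$.

*The derivative of the flux.* Extended by zero outside $\Gamma$, the field $X$ is $C^1$ away from the origin, because $q>1$. Its divergence vanishes outside $\Gamma$, and on $\Gamma$

$$\operatorname{div}X=q\,(w^pr^{-n})^{1/2}\,r^{-a}Z_\theta,\qquad \frac{|X|}r=(w^pr^{-n})^{1/2}\,r^{-a-1}g .$$

Both functions are integrable; in case (B) this uses Hardy's inequality. We may therefore integrate by parts, cutting off at $0$ and at infinity. This gives $\int\operatorname{div}X=0$. It also gives, for $0\le\eta\in C_c(\mathbb R)$,

$$\int\eta J\,dt=\int\eta(u)\,\nabla u\cdot X\,dx=-\int\Big(\int_{-\infty}^{u(x)}\eta\Big)\operatorname{div}X\,dx .$$

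Hence $J(t)=-\int_{\{u>t\}}\operatorname{div}X$ for a.e. $t$. We replace $J$ by this representative. It tends to $0$ as $t\to\pm\infty$, and by the coarea formula it is absolutely continuous with $J'=\int_{\Sigma_t}g^{-1}\operatorname{div}X$. The Cauchy–Schwarz inequality gives

$$J'^2\le q^2\mu\,\zeta\quad\text{a.e.} \tag{3.5}$$

*Hölder's inequality on a level set.* Write $J=\sigma y^q$. We have the factorization

$$\frac{w^pr^{-n}}g=(w^qr^{-d})^{\frac{2\theta}d}\,(\phi^s)^{\frac{\theta(d-2)}d}\,\Big(\frac{\phi^2}{r^2}\Big)^{1-\theta},$$

and the three outer exponents add up to $1$. Since $2q\theta/d=p-2$, it follows that

$$\mu\le y^{p-2}P_1^\theta P_0^{1-\theta}\le y^{p-2}\big(\theta P_1+(1-\theta)P_0\big). \tag{3.6}$$

*The one-dimensional problem.* Both sides of (3.4) are homogeneous of degree $2$ in $u$, so we may assume $\max y=1$. On the open set $\{y>0\}$, the function $y$ is locally absolutely continuous and $0<\mu<\infty$ a.e. There (3.5) and (3.6) give

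$$\zeta+\ell^2\big(\theta P_1+(1-\theta)P_0\big)\ \ge\ \frac{\sigma^2y^py'^2}\mu+\ell^2\mu\,(y^{2-p}-1)+\ell^2\mu\ \ge\ 2\sigma\ell\sqrt{y^2-y^p}\,|y'|+\ell^2\mu .$$

The function $y$ goes from $0$ to $1$ and back to $0$, and $\mu=0$ a.e. on $\{y=0\}$. Integrating and using (3.2), we find that the left side of (3.4) is at least

$$\ell^2\Big(\frac{p-2}2\,\sigma N+M\Big)\ \ge\ \frac p2\,\ell^2(\sigma N)^{1-\frac2p}M^{\frac2p}.$$

The last step is the weighted arithmetic–geometric mean inequality. This proves (3.4).

Equality in (3.4) forces equality in (3.5) for a.e. $t$. In case (B) this means that $Z_1g^{-p/2}$ is constant on almost every $\Sigma_t$. Its tangential gradient then vanishes on $\Gamma$ by continuity. ∎

## 4. The sharp inequality

### 4.1 Proof of (1.2)

Let $a=0$ and $p=2^*$, and let $u$ satisfy (B). Integrate (3.3) with $\lambda=\frac{d-1}{2d}$, so that $1-\lambda=\frac1d+\lambda=\frac n{2d}$. Since $\int(\Delta u)^2=\int|\nabla^2u|^2$,

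$$\int(\Delta u)^2=\int\Big(Z_1^2+\frac nd|\nabla_Tg|^2+\frac n{2d}g^2|\mathring A|^2+\frac{n^2}{4d^2}g^2H^2\Big).$$

By the coarea formula,

$$\int_{\mathbb R}\mathcal Q_{\Sigma_t}(\sqrt g)\,dt=\int\Big(\frac{|\nabla_Tg|^2}{d(d-2)}+\frac{g^2H^2}{d^2}\Big)dx .$$

Combining these gives the identity

$$\int(\Delta u)^2=\int Z_1^2+\frac{n^2}4\int_{\mathbb R}\mathcal Q_{\Sigma_t}(\sqrt g)\,dt+\mathcal R(u), \tag{4.1}$$

where

$$\mathcal R(u)=\int_\Gamma\Big(\frac n{2(n-1)}\,g^2|\mathring A|^2+\frac{3n(n-4)}{4(n-1)(n-3)}\,|\nabla_Tg|^2\Big)dx .$$

Proposition 4 gives $\mathcal Q_{\Sigma_t}(\sqrt g)\ge P_1(t)$. Proposition 5 with $\ell=n/2$ then yields

$$\delta(u)\ \ge\ \mathcal R(u)\ \ge\ 0. \tag{4.2}$$

In particular (4.2) holds on $C_c^\infty$. The integrand of $\mathcal R$ is a nonnegative continuous function of $(\nabla u,\nabla^2u)$ where $\nabla u\ne0$. By density and Fatou's lemma, (4.2) holds for every $u\in\mathcal D$. This proves (1.2).

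### 4.2 Dimension three

Formula (3.1) is also valid for $n=3$, and it is classical that $F_*$ minimizes the resulting one-dimensional quotient. So the radial constant is $C_3$.

Let $\mathbb P=\nabla\Delta^{-1}\operatorname{div}$ be the projection onto gradient fields. Put $W=(1+|x|^2)^{-1/2}$ and define $u\in\mathcal D$ by $\nabla u=\mathbb P(We_1)$. Then $\Delta u=\partial_1W$, so

$$\|\Delta u\|_2^2=\tfrac13\|\nabla W\|_2^2=\tfrac13S_3\|W\|_6^2 .$$

Since $\sum_i\mathbb P_{ii}$ is the identity and $W$ is radial, $\int W^5\partial_1u=\frac13\int W^6$. Hölder's inequality gives $\|\nabla u\|_6\ge\frac13\|W\|_6$. Thus $\|\Delta u\|_2^2\le3S_3\|\nabla u\|_6^2$.

## 5. Classification of extremals

Let $p=2^*$. By §3.1, $u_*$ is an extremal. Multiples, translations and dilations of extremals are extremals.

For $n=4$, the inversion $\iota(x)=x/|x|^2$ also preserves both sides of (1.2). On $C_c^\infty(\mathbb R^4\setminus\{0\})$ this follows from $\Delta^2(u\circ\iota)=|x|^{-8}(\Delta^2u)\circ\iota$ and a change of variables. That space is dense in $\mathcal D$, because an $L^2(\mathbb R^4)$ function harmonic off the origin is zero. So all the functions listed in Theorem 1 are extremals.

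Conversely, let $u$ be a nonconstant extremal.

**Step 1: regularity.** After multiplying $u$ by a constant, the Euler–Lagrange equation for $U=\nabla u$ is

$$U=\mathcal T(VU),\qquad \mathcal T=(-\Delta)^{-1}\mathbb P,\qquad V=|U|^{p-2}\in L^{n/2}.$$

Fix $m$ with $\frac n{n-2}<m<\infty$. The Hardy–Littlewood–Sobolev and Calderón–Zygmund inequalities give $\|\mathcal T(V_1G)\|_m\le C\|V_1\|_{n/2}\|G\|_m$ for all $V_1$ and $G$.

Split $V=V_1+V_2$ with $V_2=V\mathbf 1_{\{|x|\le R,\ |U|\le R\}}$. For large $R$, the map $G\mapsto\mathcal T(V_1G)$ is a contraction on both $L^p$ and $L^m$. Also $\mathcal T(V_2U)\in L^p\cap L^m$. The Neumann series shows that $U\in L^m$.

Elliptic regularity now gives $U\in W^{2,m}$, and then $U\in W^{3,m}$, for all large $m$. So $u\in C^3$ and $\nabla u$ is bounded. Since $\nabla u\in L^m$ for some $m<n$, we may subtract a constant so that $u\in L^{nm/(n-m)}$. Being Lipschitz, $u$ then tends to $0$ at infinity.

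On $\Gamma$, the equation $\Delta^2u=-\operatorname{div}(g^{p-2}\nabla u)$ is elliptic with an analytic nonlinearity. So $u$ is real analytic there [Mo]. Thus $u$ satisfies (B).

**Step 2: symmetry near one level set.** Equality must hold in every step of §4.1. This gives:

* (i) $\mathring A=0$ on $\Gamma$, and also $\nabla_Tg=0$ if $n\ge5$;
* (ii) $\nabla_T(Z_1g^{-p/2})=0$ on $\Gamma$;
* (iii) for some $t_0$, the set $\Sigma_{t_0}$ is a round sphere on which $g^{-1/(d-2)}$ is affine.

The flow of $\nabla u/g^2$ identifies a neighbourhood of $\Sigma_{t_0}$ with $(t_0-\varepsilon,t_0+\varepsilon)\times\Sigma_{t_0}$, the first coordinate being $u$.

Let $n\ge5$. By (i), $g$ is a function of $u$ in this neighbourhood and $\partial_\nu\nu=0$. So the nearby level sets are spheres concentric with $\Sigma_{t_0}$.

Let $n=4$. In the flow coordinates, $g^2|dx|^2=dt^2+\gamma_t$ for a family of metrics $\gamma_t$ on $\Sigma_{t_0}$. Since $\mathring A=0$,

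$$\partial_t\gamma_t=2g^{-2}\big(g_\nu+\tfrac13gH\big)\gamma_t=2Z_1g^{-2}\gamma_t .$$

By (ii), $\gamma_t=f(t)^2\gamma_{t_0}$ for a positive function $f$. By (iii), $1/g$ is affine on $\Sigma_{t_0}$, so $\gamma_{t_0}$ is a round metric. The neighbourhood is therefore conformally diffeomorphic to a Euclidean annulus, by a map taking level sets to concentric spheres. By Liouville's theorem this map is a Möbius transformation.

In both cases, after applying a symmetry, we may assume that the extremal $u$ is radial with $g>0$ on an annulus centred at $0$.

**Step 3: global symmetry.** Let $\Omega$ be the component of $\Gamma$ containing this annulus. By analyticity, $x_i\partial_ju-x_j\partial_iu=0$ on $\Omega$ for all $i,j$. So $g$ is constant along rotation orbits as long as they stay in $\Omega$. Since $g=0$ on $\partial\Omega$, they never leave it. Hence $\Omega$ is rotation invariant and $u$ is radial on $\Omega$.

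The field $U$ is $C^1$ and vanishes on $\partial\Omega$. So $U\mathbf 1_\Omega$ and $U\mathbf 1_{\mathbb R^n\setminus\Omega}$ are curl-free fields in $\dot H^1$, and their Dirichlet energies add up to that of $U$. Apply (1.2) to each of them. Strict subadditivity of $t\mapsto t^{2/p}$ shows that $U=0$ outside $\Omega$. Thus $u$ is radial.

Its profile $F\in H^1(\mathbb R)$ in (3.1) solves $-F''+\ell^2F=\kappa|F|^{p-2}F$ for some $\kappa>0$. By the first integral of this equation, $F$ is a multiple of a translate of $F_*$. This completes the proof of Theorem 1. ∎

## 6. Stability: proof of Theorem 2

We follow the scheme of Bianchi and Egnell [BE]. The main point is nondegeneracy, which we deduce from the remainder in (4.2).

Since $p=2^*>2$, the functional $\delta$ is $C^2$ near $u_*$. So $\delta(u_*+\psi)=\mathcal B(\psi)+o(\|\psi\|^2)$, where

$$\mathcal B(\psi)=\|\psi\|^2-\kappa_1\int g_*^{p-2}\big(|\nabla\psi|^2+(p-2)\psi_r^2\big)+\kappa_2\Big(\int g_*^{p-1}\psi_r\Big)^2\ \ge0 .$$

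Here $g_*=u_*'(r)>0$, and $\kappa_1,\kappa_2$ are positive constants. As $g_*^{p-2}\in L^{n/2}$, the form $\mathcal B$ is a compact perturbation of $\|\cdot\|^2$. Its kernel $K$ is therefore finite dimensional, and $\mathcal B$ is coercive on $K^\perp$.

Differentiating the symmetries at $u_*$ gives the space $T\subset\mathcal D$ spanned by $u_*$, $x\cdot\nabla u_*$, the functions $\partial_iu_*$, and, if $n=4$, the functions $|x|^2\partial_iu_*$. Since $\delta$ vanishes on $\mathcal M$, we have $T\subset K$.

**Lemma 6.** $K=T$.

**Proof.** The form $\mathcal B$ decouples in spherical harmonics. So it suffices to consider a nonzero $\psi=f(r)Y(\omega)\in K$, where $Y$ is a spherical harmonic of degree $k$. The function $f$ solves a linear ODE and is smooth on $(0,\infty)$.

Let $\nabla_S$ denote the covariant derivative on the unit sphere. For $u_*+\varepsilon\psi$, at any fixed $x\ne0$, we have up to errors $O(\varepsilon^2)$

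$$\nu=\omega+\frac{\varepsilon f}{rg_*}\nabla_SY,\qquad g\mathring A=\frac{\varepsilon f}{r^2}(\nabla_S^2Y)^\circ,\qquad\nabla_Tg=\frac\varepsilon r\Big(f'-\frac{g_*'}{g_*}f\Big)\nabla_SY ,$$

where $\circ$ denotes the trace-free part. By (4.2), $\mathcal R(u_*+\varepsilon\psi)=o(\varepsilon^2)$. Fatou's lemma gives $(\nabla_S^2Y)^\circ=0$, so $k\le1$.

*Case $k=1$, $n\ge5$.* Fatou's lemma also gives $f'=fg_*'/g_*$. Thus $f$ is a multiple of $g_*$, and $\psi$ is a combination of the $\partial_iu_*$.

*Case $k=1$, $n=4$.* In the variable $\tau=\log r$, the equation for $f$ is $(\partial_\tau^2-1)(\partial_\tau^2-9)f=\mathcal Lf$, where $\mathcal L$ has order two and exponentially decaying coefficients. Its solutions that are square integrable near $+\infty$ form a two-dimensional space. Hardy's inequality gives $f\in L^2(d\tau)$. So $f$ is a combination of the two known solutions $g_*$ and $r^2g_*$.

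*Case $k=0$.* Subtract a multiple of $u_*$ so that $\int g_*^{p-1}\psi_r=0$. The profile of $\psi$ in (3.1) is then an $L^2$ solution of $-F''+\ell^2F=\kappa F_*^{p-2}F$, for a fixed constant $\kappa$. Such solutions form a space of dimension at most one. So the radial part of $K$ has dimension at most two, and it is spanned by $u_*$ and $x\cdot\nabla u_*$. ∎

Suppose now that Theorem 2 fails. Then there are $u_j\notin\mathcal M$ with $\|u_j\|=1$ and

$$\delta(u_j)/\operatorname{dist}(u_j,\mathcal M)^2\to0. \tag{6.1}$$

Since $0\in\mathcal M$, we have $\delta(u_j)\to0$. The fields $\nabla u_j$ are thus bounded in $\dot H^1$ and do not tend to $0$ in $L^{2^*}$. After translations and norm-preserving dilations, a subsequence converges weakly and a.e. to some $\nabla u\ne0$; see [Gé].

By the Brezis–Lieb lemma [BL] and (1.2),

$$C_n\big(\|\nabla u\|_p^p+\|\nabla(u_j-u)\|_p^p\big)^{2/p}+o(1)=\|u\|^2+\|u_j-u\|^2\ge C_n\big(\|\nabla u\|_p^2+\|\nabla(u_j-u)\|_p^2\big).$$

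Since $p>2$, this forces $\|\nabla(u_j-u)\|_p\to0$. It then follows that $u\in\mathcal M$ and $\|u_j-u\|\to0$.

The symmetries listed in Theorem 1, including multiplication by nonzero constants, act on $\mathcal D$ by similarities. They preserve the ratio in (6.1) and are transitive on $\mathcal M\setminus\{0\}$. So we may assume that $u_j\to u_*$.

Symmetries near the identity sweep out a $C^1$ submanifold through $u_*$ with tangent space $T$. Take a nearest point to $u_j$ on this submanifold, and move it to $u_*$ by a symmetry. We may then assume that $u_j=u_*+\psi_j$ with $\psi_j\perp T$ and $\psi_j\to0$. By Lemma 6 there is $\kappa>0$ such that, for large $j$,

$$\delta(u_j)\ge\kappa\|\psi_j\|^2\ge\kappa\operatorname{dist}(u_j,\mathcal M)^2 .$$

This contradicts (6.1). ∎

## 7. Weights: proof of Theorem 3

Let $u\in C_c^\infty(\mathbb R^n)$ and $E=\int r^{-2a}(\Delta u)^2$. We prove the two estimates

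$$E\ \ge\ \int r^{-2a}Z_j^2\,dx+\ell^2\int_{\mathbb R}P_j\,dt,\qquad j=0,1. \tag{7.1}$$

Since $Z_\theta=\theta Z_1+(1-\theta)Z_0$, convexity and Proposition 5 then give (1.1) with the constant $C(n,a,p)$. If $p=2^*$, only $j=1$ is needed. Sharpness was shown in §3.1.

### 7.1 Three integral identities

On $\Gamma$ put

$$d\mathfrak m=r^{-2a-2}g^2\,dx,\qquad z_j=\frac{rZ_j}g,\qquad h=\frac{rH}d,\qquad v=\frac{r\nabla_Tg}g,\qquad e=\omega-c\nu .$$

Then $|e|^2=1-c^2$ and $z_1=z_0-\frac12(h-c)$. These quantities all lie in $L^2(\mathfrak m)$. We claim that

$$\int r^{-2a}\big((\Delta u)^2-|\nabla^2u|^2\big)dx=2a\int(d\,hc-v\cdot e)\,d\mathfrak m, \tag{7.2}$$

$$\int2z_0c\,d\mathfrak m=-\int(|e|^2+v\cdot e)\,d\mathfrak m, \tag{7.3}$$

$$d\int(hc-c^2)\,d\mathfrak m=\int\big(v\cdot e+(n-3-2a)|e|^2\big)d\mathfrak m. \tag{7.4}$$

For (7.2), integrate by parts using $(\Delta u)^2-|\nabla^2u|^2=\operatorname{div}(g^2H\nu-g\nabla_Tg)$. The field on the right is the smooth field $\Delta u\,\nabla u-\nabla^2u\,\nabla u$.

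For (7.3), integrate the divergence of $r^{-2a-1}g^2c\,\nu=r^{-2a-2}(x\cdot\nabla u)\nabla u$, using $r\partial_\nu c=|e|^2+v\cdot e$. There are no boundary terms at the origin because $n-2-2a>0$.

For (7.4), Sard's theorem shows that almost every $\Sigma_t$ is a closed hypersurface avoiding $0$. On it,

$$\operatorname{div}_{\Sigma_t}(r^{-2a-1}g\,e)=r^{-2a-2}g\,\big(v\cdot e-(2a+2)|e|^2+d-d\,hc\big).$$

Integrate this over $\Sigma_t$, and then in $t$.

### 7.2 The case $j=0$

Here $\int P_0\,dt=\int d\mathfrak m$. Use (3.3) with $\lambda=\frac12$ and discard the term with $\mathring A$. We have $\frac rg(g_\nu+\frac12gH)=z_0+(a+\frac12)c$. So (7.2) and (7.3) give

$$E-\int z_0^2\,d\mathfrak m\ge\int\Big[|v|^2-a\,v\cdot e-(a+\tfrac12)(|e|^2+v\cdot e)+\tfrac{n^2-1}4h^2+ad\,hc+(a+\tfrac12)^2c^2\Big]d\mathfrak m .$$

Since $h^2\ge2hc-c^2$, the last three terms are at least $d(\ell+\frac12)(hc-c^2)+\ell^2c^2$. By (7.4),

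$$E-\int(z_0^2+\ell^2)\,d\mathfrak m\ge\int\Big[|v|^2+\Big(\frac n2-a\Big)v\cdot e+\Big(\frac{n^2}4-(a+1)(n+2+3a)\Big)|e|^2\Big]d\mathfrak m .$$

This quadratic form in $(v,e)$ is nonnegative if

$$D(a):=n^2-4(a+1)(n+2+3a)-\Big(\frac n2-a\Big)^2\ge0 .$$

The function $D$ is concave, and

$$D(-\tfrac n4)=\tfrac{11}{16}n^2+n-8,\qquad D(-\tfrac12)=\tfrac34n^2-\tfrac52n-\tfrac54,\qquad D(0)=\tfrac34n^2-4n-8 .$$

The first two values are positive for $n\ge4$, and the third is positive for $n\ge7$. This proves (7.1) for $j=0$ in all the required cases.

### 7.3 The case $j=1$

Put $\tilde v=v-2ae$, so that $\nabla_T\phi=\phi\,\tilde v/(2r)$. Proposition 4 gives

$$\int P_1\,dt\le\int\Big(\frac{|\tilde v|^2}{d(d-2)}+h^2\Big)d\mathfrak m. \tag{7.5}$$

Use (3.3) with $\lambda=\frac{d-1}{2d}$, for which $\frac rg(g_\nu+\lambda gH)=z_1+ac$. By (7.2) and (7.3),

$$E-\int z_1^2\,d\mathfrak m\ge\int\Big[\frac nd(|v|^2-a\,v\cdot e)-a(|e|^2+v\cdot e)+\frac{n^2}4h^2+ad\,hc+a(a+1)c^2\Big]d\mathfrak m .$$

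Subtract $\ell^2$ times (7.5). The coefficient of $h^2$ becomes $-a(n+a)\ge0$. Using $h^2\ge2hc-c^2$ again, the terms in $h$ and $c$ are at least $-a(2\ell+1)(hc-c^2)$.

Now apply (7.4), substitute $v=\tilde v+2ae$, and write $\alpha=-a\in[0,n/4]$. The result is

$$E-\int z_1^2\,d\mathfrak m-\ell^2\int P_1\,dt\ \ge\ \frac1d\int\Big[D_1|\tilde v|^2-\alpha(n+2\alpha)\,\tilde v\cdot e+\alpha D_2|e|^2\Big]d\mathfrak m,$$

where

$$D_1=n-\frac{\ell^2}{n-3},\qquad D_2=n^2-n-4-2\alpha(n-4)\ \ge\ \frac{n^2}2 .$$

It remains to check that $4D_1D_2\ge\alpha(n+2\alpha)^2$.

* If $n\ge5$, then $D_1\ge\frac38n$. Hence $4D_1D_2\ge\frac34n^3>\frac9{16}n^3\ge\alpha(n+2\alpha)^2$.
* If $n=4$, then $\alpha\le1$, $D_1=\alpha(4-\alpha)\ge3\alpha$ and $D_2=8$. Hence $4D_1D_2\ge96\alpha\ge\alpha(4+2\alpha)^2$.

This proves (7.1) for $j=1$, and with it Theorem 3. ∎
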